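\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\size}{size}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vep}{\varepsilon}
\newcommand{\be}{\boldsymbol e}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bz}{\boldsymbol z}
\numberwithin{equation}{section}

\begin{document}

\title[Freiman's theorem]{Exact bounds in Freiman's theorem\\ and the additive volume of a set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P70, 11B30, 52A39, 52B20}
\keywords{Freiman's theorem, additive volume, mixed volume}

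\begin{abstract}
We prove that if $K$ is large, then a finite set $A$ of integers with $|A+A| \le K|A|$ lies in a
generalized arithmetic progression of rank at most $2K-2$ and size at most $2^{2K-2}|A|/(2K-1)$.
Both bounds are attained when $2K$ is an integer. We also prove G.~A.~Freiman's conjectured formula
for the largest additive volume of a set with given $|A|$ and $|A+A|$ up to a constant factor, in the
range $|A+A| \le (\frac12 - \vep)|A|^2$. For most large $K$ we find the exact maximum of the ratio
of additive volume to cardinality. The volumes are estimated by a form of Schinzel's determinant
inequality for lattice polytopes.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a finite, nonempty subset of $\Z$, or of any torsion-free abelian group. Throughout the
paper we write $k = |A|$ and $T = |A+A|$. A {\it progression} of {\it rank} $r$ and {\it size}
$N_1 N_2 \cdots N_r$ is a set
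\begin{equation*}
P = \{x_0 + n_1 x_1 + \cdots + n_r x_r : 0 \le n_i < N_i\},
\end{equation*}
where the sums are not required to be distinct. By a theorem of G.~A.~Freiman \cite{freiman1973}, if
$T \le Kk$ then $A$ lies in a progression of rank at most $d(K)$ and size at most $F(K)k$. The problem
of finding the best functions $d$ and $F$ has a long history. After the proofs of Ruzsa
\cite{ruzsa1994} and Bilu \cite{bilu1999}, Chang \cite{chang2002} obtained
$\log F(K) \le K^{2+o(1)}$. Schoen \cite{schoen2011} reduced this to $K^{1+o(1)}$, and Sanders
\cite{sanders2012} to $K(\log K)^{O(1)}$. The estimates behind the last bound have since been improved
(see \cite{sanders2013}, \cite{raghavan2025}, \cite{fei2026}, and \cite{hosseini2026}). However, the
usual passage from these estimates to a single progression loses a logarithm in the exponent, and we
have found no bound of the form $\log F(K) = O(K)$ in the literature. Our first result gives the best
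possible bounds when $K$ is large.

\begin{theorem}\label{thm1}
There is an absolute constant $K_0$ with the following property. If $K \ge K_0$ and
$|A+A| \le K|A|$, then $A$ is contained in a progression of rank at most $2K-2$ and size at most
\begin{equation}\label{intro1}
\frac{2^{2K-2}}{2K-1}\,|A|.
\end{equation}
If $2K$ is an integer then neither bound can be lowered, even at the expense of the other.
\end{theorem}

In vector spaces over a finite field, results of this precision have been obtained by the method of
compressions (see Green and Tao \cite{green2009}, Even-Zohar \cite{evenzohar2012}, and Even-Zohar and
Lovett \cite{evenzohar2014}). The last of these papers has the factor $p^{2K-2}/(2K-1)$, for an odd
prime $p$, in place of the factor in (\ref{intro1}).

Freiman also measured a set by its convex hull. A bijection $\phi$ between two sets is a {\it Freiman
isomorphism} if $x+y = x'+y'$ is equivalent to $\phi(x)+\phi(y) = \phi(x')+\phi(y')$. The
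{\it dimension} of $A$ is the largest $d$ such that $A$ is isomorphic to a subset of $\Z^d$ lying in no
hyperplane. The {\it additive volume} $\vol(A)$ is the least number of lattice points in the convex
hull of such a subset of $\Z^d$. If $k \ge 4$ and $T \le \binom k2 + 2$, we can write
\begin{equation}\label{intro2}
T = ck - \binom{c+1}{2} + b + 2, \quad\text{where $2 \le c \le k-2$ and $0 \le b \le k-c-1$,}
\end{equation}
with integers $b$ and $c$. The number
\begin{equation*}
\mu(k, T) = 2^{c-2}(k-c+b+1)
\end{equation*}
depends only on $k$ and $T$, and there are sets with these parameters and with volume $\mu(k,T)+1$.
The next result determines the order of magnitude of the largest volume.

\begin{theorem}\label{thm2}
For each $\vep > 0$ there is a constant $\gamma(\vep)$ with the following property. If $A$ satisfies
{\rm (\ref{intro2})} and $T \le (\frac12 - \vep)k^2$, then
\begin{equation}\label{intro3}
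\vol(A) \le \gamma(\vep)\, \mu(k, T).
\end{equation}
\end{theorem}

For example, if $T = Kk$ and $k \ge K^2$ then $c = K + O(1)$, and so the largest volume lies between
two absolute constant multiples of $2^K k$. When only the ratio $T/k$ is prescribed we can remove the
constant.

\begin{theorem}\label{thm3}
Let $\vep > 0$, and let $n$ be an integer that is sufficiently large in terms of $\vep$. If
$|A+A| \le (\frac n2 - \vep)|A|$, then
\begin{equation}\label{intro4}
\vol(A) \le \frac{2^{n-2}+1}{n}\,|A|.
\end{equation}
\end{theorem}

The set $\{0, 1, 2, 4, \dots, 2^{n-2}\}$ has dimension $1$, has $\binom n2 + 2$ sums, and gives equality
in (\ref{intro4}). Therefore the maximum of $\vol(A)/|A|$ over all sets with $|A+A| \le K|A|$ is exactly
$(2^{n-2}+1)/n$ whenever $\frac{n-1}{2} + \frac 2n \le K \le \frac n2 - \vep$.

\section{A conjecture of G. A. Freiman}

The following conjecture was proposed in 2008, and is stated in \cite{freiman2014} and
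\cite{freiman2016}.

\begin{conjecture}\label{con1} {\sc [G.~A.~Freiman]}
If $A$ satisfies {\rm (\ref{intro2})} then $\vol(A) \le \mu(k,T) + 1$.
\end{conjecture}

Equality holds for the set
\begin{equation*}
\{0, 1, \dots, k-c\} \cup \{2^i(k-c+b+1) : 0 \le i \le c-2\}.
\end{equation*}
The case $c = 2$ is Freiman's $3k-4$ theorem. Freiman and Serra \cite{freiman2016} proved the
conjecture for a class of sets that they call chains, and Freiman, Serra and Spiegel
\cite{freiman2018} studied it for sets contained in few arithmetic progressions. For general sets the
bounds quoted in section 1 exceed $\mu(k,T)$ by a factor that is superexponential in $c$. Theorem
\ref{thm2} reduces this factor to a constant. We do not prove Conjecture \ref{con1} itself: our
argument does not give the constant $1$, and $\gamma(\vep)$ is not shown to be bounded as
$\vep \rightarrow 0$. We have not computed $K_0$.

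Each additive relation in $A$ is a sum of two vectors of the form $\be_a - \be_{a'}$, and we show in
section 3 that imposing a relation at most doubles the volume of a lattice polytope. If $n$ relations
each have one summand in a fixed space of dimension $r$, then the loss is at most $(n+1)^r$ rather than
$2^n$. This allows us to divide $A$ into classes and to merge many classes at small cost. In section 5
we show that when no cheap merging is possible, the sums of the classes are nearly disjoint. To prove
Theorem \ref{thm2} we use this information, together with a covering theorem from section 4, to build
a new partition with a smaller error term. We repeat this until the error is bounded.

We write $nX$ for the $n$-fold sumset of $X$, which is a dilate when $X$ is convex. The {\it excess} of
two finite, nonempty sets is the nonnegative integer
\begin{equation*}
\ex(X, Y) = |X+Y| - |X| - |Y| + 1.
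\end{equation*}

\section{Schinzel's inequality for lattice polytopes}

If $Q$ is a lattice polytope of dimension $m$, we write $D(Q)$ for $m!$ times its volume relative to
the lattice in its affine hull. A point has $D = 1$. Suppose that we adjoin a lattice point outside $Q$
and form the convex hull. If the dimension increases then $D$ is multiplied by a positive integer, and
otherwise $D$ increases by at least $1$. Hence $D$ is monotone under inclusion. By adjoining the lattice
points of $Q$ in the order given by a generic linear form, we also see that $Q$ contains at most
$D(Q) + m$ lattice points.

A.~Schinzel \cite{schinzel1978} proved a determinant inequality in which each vector
$\be_i + \be_j - \be_m - \be_n$ contributes the factor $2$. Akhtari and Vaaler \cite{akhtari2024}
extended it to exterior products, by using convexity in each variable to reduce to the vectors
$\pm\be_i$ and $\be_i - \be_j$. The next lemma applies that reduction to a mixed volume.

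\begin{lemma}\label{lemvol1}
Let $Q \subseteq \R^m$ be a lattice polytope of dimension $m$. Let $\bw_1, \dots, \bw_n$ be linearly
independent points of $\Z^m$, each written as a sum of vectors from $Q - Q$. Let $N$ be the number of
ways to select one summand from each $\bw_i$ so that the selected vectors are linearly independent. If
$\pi$ is the quotient map by the span of $\bw_1, \dots, \bw_n$, then with respect to the lattice
$\pi(\Z^m)$ we have
\begin{equation*}
D(\pi Q) \le N D(Q).
\end{equation*}
\end{lemma}

\begin{proof}
Let $M(\bv_1, \dots, \bv_n)$ be $m!$ times the mixed volume of $m-n$ copies of $Q$ and the segments
$[0, \bv_i]$. It vanishes if the $\bv_i$ are dependent. Otherwise we have
(see \cite[Section 5.3]{schneider2014})
\begin{equation*}
M(\bv_1, \dots, \bv_n) = (m-n)!\, \|\bv_1 \wedge \cdots \wedge \bv_n\|_2 \Vol_{m-n}(Q'),
\end{equation*}
where $Q'$ is the orthogonal projection of $Q$ along the $\bv_i$. The projection of $\Z^m$ along the
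$\bw_i$ has covolume at least $\|\bw_1 \wedge \cdots \wedge \bw_n\|_2^{-1}$, and so
$D(\pi Q) \le M(\bw_1, \dots, \bw_n)$. Mixed volumes are monotone, multilinear, and invariant under
translation. As $[0, \bu + \bv] \subseteq [0, \bu] + [0, \bv]$, the function $M$ is subadditive in each
variable. If every $\bv_i$ belongs to $Q - Q$, then each segment has a translate in $Q$, and
$M(\bv_1, \dots, \bv_n) \le D(Q)$. The lemma follows by expanding each $\bw_i$.
\end{proof}

Let $V \subseteq \R^A$ be the subspace of vectors whose coordinates sum to zero, with the lattice
$V \cap \Z^A$. Fix $a_0$ in $A$, and let $\Sigma$ be the simplex with vertices $\be_a - \be_{a_0}$. For
a rational subspace $L \subseteq V$ we write $D(L)$ for the value of $D$ at the image of $\Sigma$ in
$V/L$. Thus $D(\{0\}) = 1$. A {\it relation} is a nonzero vector
\begin{equation}\label{vol1}
(\be_x - \be_{x'}) + (\be_y - \be_{y'}), \quad\text{where $x + y = x' + y'$,}
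\end{equation}
and we write $R$ for the span of the relations. As in Konyagin and Lev \cite{konyagin2000}, the
dimension of $A$ is $d = k - 1 - \dim R$, and the images of the vertices of $\Sigma$ in $V/R$ form a
subset of $\Z^d$ that is isomorphic to $A$. Hence
\begin{equation}\label{vol2}
\vol(A) \le D(R) + d.
\end{equation}
Whenever we estimate $D(R)$, we replace $A$ by this subset of $\Z^d$. Then $R$ consists of {\it all}
$\bx$ in $V$ such that $\sum x_a a = 0$.

If $L \subseteq R$ is rational then $R/L$ has a basis of relations, and Lemma \ref{lemvol1} gives
\begin{equation}\label{vol3}
D(R) \le 2^{\dim R - \dim L} D(L), \quad\text{and in particular}\quad D(R) \le 2^{k-1-d}.
\end{equation}

Given a partition of $A$ into nonempty classes $A_1, \dots, A_s$, let $W$ be the span of the vectors
$\be_a - \be_{a'}$ with $a$ and $a'$ in the same class. A {\it model} of $A$ is such a partition
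together with a rational subspace $L \subseteq R \cap W$. We define its {\it rank} and its
{\it weight} by
\begin{equation*}
r = \dim W - \dim L, \quad\text{and}\quad \Psi = s + r + \log_2\bigl(D(L)/k\bigr).
\end{equation*}
Because $\dim L = k - s - r$, it follows from (\ref{vol3}) that every model satisfies
\begin{equation}\label{vol4}
D(R) \le 2^{\Psi} k.
\end{equation}

\begin{lemma}\label{lemvol2}
Let $\psi : \Z^r \rightarrow \Z^d$ be a homomorphism, and let $Q_1, \dots, Q_s$ be lattice polytopes in
$\R^r$. If each class $A_i$ lies in a translate of $\psi(Q_i \cap \Z^r)$, then the partition belongs to
a model of rank at most $r$ with $D(L) \le D(Q_1 + \cdots + Q_s)$.
\end{lemma}

\begin{proof}
After translating the $Q_i$ and passing to their span, we may assume that their sum has dimension $r$.
For $a$ in $A_i$ choose $\phi(a)$ in $Q_i \cap \Z^r$ so that $a - \psi(\phi(a))$ is constant on $A_i$.
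Let $L$ be the kernel of the linear map given by $\be_a \mapsto (\be_i, \phi(a)) \in \Z^s \times \Z^r$.
Then $L \subseteq R \cap W$, and $W/L$ embeds in $\R^r$. The image of $\Sigma$ lies in a translate of
the convex hull $Q$ of the sets $\{\be_i\} \times Q_i$, and so $D(L) \le D(Q)$. Write
\begin{equation*}
\Vol_r(t_1 Q_1 + \cdots + t_s Q_s) = \sum_{|\alpha| = r} c_{\alpha} t^{\alpha},
\quad\text{where $c_{\alpha} \ge 0$.}
\end{equation*}
Integration over the simplex gives
$D(Q) = \sum \alpha!\, c_{\alpha} \le r! \sum c_{\alpha} = D(Q_1 + \cdots + Q_s)$.
\end{proof}

\section{A covering theorem}

A progression is {\it symmetric} if it has the form $\{\sum n_i x_i : |n_i| \le N_i\}$. We say that a
set $P$ {\it controls} a partition if $P$ contains the difference of any two elements of the same class.

\begin{theorem}\label{thmcov}
Let $\tau$ be sufficiently large, and let $B \subseteq C$ be finite, nonempty sets with
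$|B + C| \le \tau |B|$. Then there is a symmetric progression $P$, of rank at most $\tau^{0.55}$ and
size at most $2^{\tau^{0.55}}|B|$, that controls a partition of $C$ into at most $32\tau$ classes.
Moreover, $P$ contains the set
\begin{equation*}
Z = \big\{z : |(B+z) \setminus B| \le (\log \tau)^{-8}|B|\big\}.
\end{equation*}
\end{theorem}

The proof uses the following lemma to reduce the number of classes.

\begin{lemma}\label{lemcov}
Let $B$, $C$, and $\tau$ be as in Theorem {\rm \ref{thmcov}}, and let a symmetric progression $P$ control
a partition $C_1, \dots, C_s$ of $C$, where $s \ge 32\tau$. Then there is a subset $S \subseteq C$ with
$|S| = O(\sqrt{\tau})$ such that $4P + 2(S - S)$ controls a partition of $C$ into at most $63s/64$
classes.
\end{lemma}

\begin{proof}
Choose $x_i$ in $C_i$. For a nonempty set $S$, join $i \not= j$ by an edge if
$x_i - x_j \in S - S + P$, and say that $S$ {\it links} the vertices that are not isolated. These
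vertices can be partitioned into stars with at least two vertices each. If we unite the classes in each
star, the new partition is controlled by $4P + 2(S-S)$. So it suffices to link $s/32$ indices.

Let $q = \lceil \sqrt{\tau}\, \rceil$. Start with one element of $C$, and adjoin at most two elements at
a time as long as this links at least $s/q$ new indices. We reach a set $S_0$ with $|S_0| \le 2q+1$. Let
$U$ be the set of indices that $S_0$ does not link. We may assume that $|U| \ge s/2$. For all $y$ and
$y'$ in $C$ we have
\begin{equation}\label{cov1}
\bigl|\{j \in U : x_j + y - y' \in C \setminus C_j\}\bigr| < s/q,
\end{equation}
because adjoining $y$ and $y'$ would link these indices.

Let $w = \lceil |B|/2s \rceil$. Divide each set $B \cap C_i$ into {\it cells} of exactly $w$ elements,
discarding at most $w-1$ elements. The union $B'$ of the cells has $|B'| \ge |B|/2$. Call $(i, b)$ in
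$U \times B'$ {\it popular} if the equation
\begin{equation}\label{cov2}
x_i + b = x_j + b'
\end{equation}
has at least $s/8\tau$ solutions $(j, b')$ in $U \times B'$. There are at least $s|B|/4$ pairs and at
most $\tau|B|$ sums, so at least $s|B|/8$ pairs are popular. Hence at least $s/16$ indices $i$ belong to
$|B|/16$ or more popular pairs.

Fix such an $i$. If $(i, b)$ is popular, then (\ref{cov2}) has at least $s/8\tau - 2 \ge s/16\tau$
solutions with $j \not= i$ and $b \notin C_j$. The corresponding elements $b'$ lie in distinct cells,
because the indices in $U$ are not linked. Draw arcs from $b$ to exactly
$g = \lceil ws/16\tau \rceil$ elements of these cells. By (\ref{cov1}) with $y = b'$ and $y' = x_i$,
each element of $B$ receives at most $ws/q \le 16qg$ arcs. The density $p$ of the arcs in $B \times B$
satisfies
\begin{equation*}
p \ge \frac{g}{16|B|} \ge \frac{1}{512\tau}.
\end{equation*}
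By (\ref{cov2}), a set that contains both ends of an arc links $i$.

Now let $t = 1000q$, and choose $y_1, \dots, y_t, y_1', \dots, y_t'$ independently and uniformly from
$B$. The number of arcs among the pairs $(y_{\mu}, y'_{\nu})$ has mean $t^2 p$, and variance at most
\begin{equation*}
t^2 p + 17qg\, t^3 p/|B| \le t^2 p + 272\, q t^3 p^2.
\end{equation*}
By Chebyshev's inequality the chosen elements link $i$ with probability at least $\frac12$. Therefore
some choice links at least $s/32$ indices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcov}]
As $|B+B| \le \tau|B|$, a theorem of Sanders \cite[Theorem 1.1]{sanders2012} shows that $2B - 2B$
contains a symmetric progression $M$ of rank $O(\log^6 \tau)$ with
\begin{equation*}
\size(M) = |M| \ge \exp\bigl(-O(\log^7 \tau)\bigr)|B|.
\end{equation*}
The Pl\"unnecke--Ruzsa inequality (see \cite{tao2006}) gives $|3C - 3C| \le \tau^6 |B|$.

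We first use a doubling argument like that of Chang \cite{chang2002}. Let $M_0 = M$. As long as there is
a point $z_j$ in $Z$ outside $M_{j-1} - M_{j-1}$, put $M_j = M_{j-1} + \{0, z_j\}$, so that
$|M_j| = 2^j|M|$. The function $z \mapsto |(B+z) \setminus B|$ is subadditive. Hence a sum of fewer than
$\log^8 \tau$ elements of $Z$ belongs to $B - B$, and $M_j \subseteq 3B - 3B$ for $j < \log^8 \tau$. It
follows that the process stops after $O(\log^7 \tau)$ steps, and then $Z$ is contained in
\begin{equation*}
P_0 = 4M + \sum_j \{-z_j, 0, z_j\}.
\end{equation*}

By Ruzsa's covering lemma, $C$ is covered by $|C + M|/|M|$ or fewer translates of $M - M$. So $P_0$
controls a partition of $C$ into $\exp(O(\log^7 \tau))$ classes. After $O(\log^7 \tau)$ applications of
Lemma \ref{lemcov} at most $32\tau$ classes remain. Each application replaces a progression of rank $r$
by one of rank $r + |S|$, and multiplies the size by at most $4^r 5^{|S|}$. The final progression has
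rank $O(\sqrt{\tau}\log^7 \tau)$ and size at most $\exp(O(\sqrt{\tau}\log^{14}\tau))|B|$.
\end{proof}

In the following corollary the bounds for the rank and for $D(L)/k$ do not depend on $s$.

\begin{corollary}\label{corcov}
Let $\tau$ be sufficiently large, let $C_1, \dots, C_s$ be a partition of $A$, and let
$B \subseteq C_1$ be a nonempty set such that
\begin{equation*}
\sum_{j=1}^s \bigl(|B + C_j| - |B|\bigr) \le \tau |B|.
\end{equation*}
Then $A$ has a model with at most $s + \tau^{1.01}$ classes, rank at most $\tau^{0.6}$, and
$D(L) \le 2^{\tau^{0.6}} k$.
\end{corollary}

\begin{proof}
Write $|B + C_j| = (1 + \vep_j)|B|$ and $\lambda = \log^9 \tau$. Call $C_j$ {\it thin} if $j \not= 1$
and $\vep_j \le 1/\lambda$. There are at most $1 + \lambda\tau$ other classes, and their union $C$
satisfies $|B + C| \le 2\lambda\tau|B|$. We apply Theorem \ref{thmcov} with $2\lambda\tau$ in place of
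$\tau$. The resulting progression $P$ controls a partition of $C$ into at most $64\lambda\tau$ classes,
and contains every $z$ with $|(B+z) \setminus B| \le |B|/\lambda$.

Write $P = \psi(Q \cap \Z^r)$, where $Q$ is a symmetric box and $D(Q) \le r! \size(P)$. If the kernel of
$\psi$ contains a nonzero point $\bv$ of $4Q$, we pass to the quotient by $\R\bv$. The map $\psi$ factors
through the quotient lattice because $\Z^d$ is torsion-free. As $\frac12\bv \in Q - Q$, Lemma
\ref{lemvol1} shows that $D(Q)$ at most doubles. After at most $r$ such steps we have a symmetric lattice
polytope $Q \subseteq \R^r$, for a possibly smaller $r$, such that $\psi$ is injective on
$2Q \cap \Z^r$ and
\begin{equation*}
P \subseteq \psi(Q \cap \Z^r), \qquad r \le \tau^{0.56}, \qquad D(Q) \le 2^{\tau^{0.57}} k.
\end{equation*}

Let $z \not= 0$ be a difference of two elements of a thin class $C_j$. Then $\vep_j > 0$, and $nz$
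belongs to $P$ for $1 \le n \le 1/(\lambda\vep_j)$. Let $\bz$ be the lattice point of $Q$ that maps to
$z$. For $n$ in the same range, if $(n-1)\bz \in Q$ then $n\bz \in 2Q$, and injectivity shows that
$n\bz \in Q$. By induction we get $\bz \in 2\lambda\vep_j Q$. So $C_j$ lies in a translate of
$\psi(Q_j \cap \Z^r)$ for a lattice polytope $Q_j \subseteq 2\lambda\vep_j Q$. For each class of $C$ we
use $Q$ itself. The sum of all these polytopes lies in $\lceil 66\lambda\tau \rceil Q$, and the
corollary follows from Lemma \ref{lemvol2}.
\end{proof}

\section{Merging the classes of a partition}

In this section a {\it pair} is an unordered pair $\{x, y\}$, where $x = y$ is allowed. A {\it couple}
is a set of two pairs that have no element in common.

\begin{lemma}\label{lemmer1}
Let $\theta \ge 1$, and consider $F \ge 10^5\theta^4|X|$ couples formed from a nonempty set $X$, such
that no pair occurs in more than two of them. Say that $S \subseteq X$ {\rm catches} $y$ if one of the
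couples has the form $\{y, x\}, \{u, v\}$ with $x$ and $v$ in $S$. Then some $S$ catches at least
$2\theta|S| + \frac16\sqrt{F}$ elements.
\end{lemma}

\begin{proof}
Let $Y \subseteq X$ be minimal among the sets that contain at least $\frac12 F(1 + |Y|/|X|)$ of the
couples. Counting pairs gives $|Y|^2 \ge F/2$. By minimality, each $y$ in $Y$ lies in more than
$5 \cdot 10^4 \theta^4$ couples $\{y, x\}, \{u, v\}$ contained in $Y$. Fix $y$, form the graph with the
edges $xu$ and $xv$ from these couples, and take a maximal matching, with $t$ edges. For each couple the
matching covers $x$, or it covers both $u$ and $v$. Hence
$5 \cdot 10^4\theta^4 \le 2(2t + 4t^2) \le 12t^2$, and so $t \ge 64\theta^2$.

Put each element of $Y$ into $S$ independently with probability $1/8\theta$. With probability at least
$1 - e^{-1} > \frac12$ the set $S$ contains an edge of the matching, and then it catches $y$. So the
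number of caught elements exceeds $2\theta|S|$ on average by at least $|Y|/4 \ge \frac16\sqrt F$.
\end{proof}

For $B \subseteq A$ we write
\begin{equation*}
m(B) = \binom{|B|+1}{2} - |B+B|.
\end{equation*}
For each sum in $B+B$, list the pairs with that sum and couple consecutive pairs. This gives $m(B)$
couples, and Lemma \ref{lemmer1} with $\theta = 100$ has the following consequence. Here and below
$\kappa = 10^{13}$.

\begin{corollary}\label{cormer}
If $B \subseteq A$ is nonempty and $m(B) \ge \kappa|B|$, then there is a set $S \subseteq B$ such that
at least $200|S| + \frac16\sqrt{m(B)}$ elements $y$ of $A$ satisfy $y - u \in S - S$ for some
$u \not= y$ in $A$.
\end{corollary}

Now let $A_1, \dots, A_s$ be a partition of $A$. For $S \subseteq \{1, \dots, s\}$ we put
\begin{equation*}
A_S = \bigcup_{i \in S} A_i, \quad\text{and}\quad
\Delta_S = (A_S - A_S) \cup \bigcup_{i=1}^s (A_i - A_i).
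\end{equation*}
Let $\Gamma(S)$ be the graph on $\{1, \dots, s\}$ in which $i \not= j$ are joined if $A_i - A_j$ meets
$3\Delta_S$. The set $S$ lies in a single component. To {\it merge along} $S$ is to unite the classes in
each component. We write $s - p(S)$ for the number of components. Then at most $2p(S)$ vertices of
$\Gamma(S)$ are not isolated.

\begin{lemma}\label{lemmer2}
Let $p = p(S)$ and $r' = r + |S|$.
\begin{itemize}
\item[(i)] If the partition is controlled by a symmetric progression $P$ of rank $r$, then the merged
partition is controlled by one of rank $r'$ and size at most $(12p+3)^{r'}\size(P)$.
\item[(ii)] If the partition belongs to a model of rank $r$, then the merged partition belongs to a model
of rank at most $r'$ with $D(L') \le (3p+1)^{r'} D(L)$. If $r' \le p/100$, the weight decreases by at
least $p/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $x_i$ in $A_i$. The progression $P_1 = 2P + \sum_{i \in S}\{-x_i, 0, x_i\}$ contains $\Delta_S$.
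Two vertices in a component are joined by a path with at most $p$ edges, so $(4p+1)P_1$ controls the
merged partition. This proves (i).

For (ii), let $W_1$ be the space $W$ for the partition in which only the classes in $S$ are united. Then
$\dim(W_1/L) \le r'$. Contract $S$ to one vertex of $\Gamma(S)$ and take a spanning forest, with
$n \le p$ edges. Each edge gives a vector
\begin{equation*}
\bw = (\be_a - \be_{a'}) + \bv_1 + \bv_2 + \bv_3
\end{equation*}
in $R$, where $a$ and $a'$ lie in the classes at its ends, and each $\bv_i$ is a lattice point in
$W_1 \cap (\Sigma - \Sigma)$. These $n$ vectors are independent modulo $W_1$, and together with $W_1$
they span the space $W'$ of the merged partition. Let $L'$ be spanned by them and $L$. Then
$\dim(W'/L') = \dim(W_1/L) \le r'$. A selection of summands that is independent modulo $L$ uses at most
$r'$ of the vectors $\bv_i$. Lemma \ref{lemvol1} therefore gives
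\begin{equation*}
D(L') \le D(L) \sum_{j \le r'} 3^j \binom pj.
\end{equation*}
The sum is at most $(3p+1)^{r'}$. If $r' \le p/100$ it is at most $(300e)^{p/100} \le 2^{p/10}$, and the
weight decreases by at least $p - p/100 - p/10$.
\end{proof}

We say that a partition is {\it $(\theta, \sigma)$-stable} if $p(S) < \theta|S| + \sigma$ for every $S$.
We also define
\begin{equation*}
f(x) = (x+1)k - \binom{x+1}{2},
\end{equation*}
so that $0 \le f(x+1) - f(x) \le k$ for $0 \le x \le k-1$.

\begin{lemma}\label{lemmer3}
Let $A_1, \dots, A_s$ be $(\theta, \sigma)$-stable, where $1 \le \theta^5 \le \sigma$. There is a
nonempty set $S_0$ of at most $4\sigma$ indices with the following property. Let $S \supseteq S_0$, let
$B = A_S$, and let $C_1, \dots, C_{s'}$ be obtained by merging along $S$. Then the pairs $\{i, j\}$ of
indices outside $S$ can be divided into good and bad pairs so that
\begin{equation}\label{mer1}
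\sum_{\text{\rm bad}} \bigl(|A_i| + |A_j|\bigr) = O\bigl((|S| + \sigma)k\bigr),
\end{equation}
and so that the nonnegative number
\begin{equation}\label{mer2}
E = \sum_{j=1}^{s'} \bigl(|B + C_j| - |B|\bigr) + \sum_{\text{\rm good}} \ex(A_i, A_j)
\end{equation}
satisfies
\begin{equation}\label{mer3}
E + \max\big\{f(s'),\ f(s) - (s - s')|B|\big\} \le T + O\bigl((|S| + \sigma)k\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $S_0$ consist of the index $1$, the indices $i$ with $|A_i| \ge k/\sigma$, and the vertices that are
not isolated in $\Gamma(\emptyset)$. Given $S$, renumber the classes so that those in $S$ come first and
the others follow in nonincreasing order of cardinality. Write each pair as $\{i, j\}$ with $i \le j$,
and order the pairs lexicographically. A pair $\{i, j\}$ outside $S$ is {\it bad} if $A_i + A_j$ meets
$A_{i'} + A_{j'}$ for some earlier pair $\{i', j'\}$. We fix one such pair and call it the {\it witness}
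of $\{i, j\}$.

Let $\beta(h)$ be the number of bad pairs with $i \le h$. We claim that
\begin{equation}\label{mer4}
\beta(h) = O\bigl(\sigma(h + \sigma)\bigr).
\end{equation}
Group these pairs according to their witness. Match the pairs in each group with one another, and match
a remaining pair with the witness. We get $F \ge \beta(h)/2$ matches, and no pair occurs in more than
two. If $\{y, x\}$ is matched with $\{u, v\}$, there are elements of the corresponding classes such that
\begin{equation}\label{mer5}
a_y - a_u \in (a_v - a_x) + 2\Delta_{\emptyset}.
\end{equation}
If $x = v$, then $y$ and $u$ would be joined in $\Gamma(\emptyset)$. This is impossible because one of
the two pairs lies outside $S_0$. So each match is a couple. It also follows from (\ref{mer5}) that an
index caught by a set $S'$ is not isolated in $\Gamma(S')$.

Every pair in these couples has an index in $H = \{1, \dots, h\}$. Hence every index that occurs either
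lies in $H$ or is caught by $H$, and the set $X$ of these indices has
$|X| \le h + 2p(H) \le 3\theta h + 2\sigma$. If $F > 10^5\theta^4|X|$, then Lemma \ref{lemmer1} gives
a set $S'$ with $p(S') \ge \theta|S'| + \frac1{12}\sqrt F$, and stability implies that
$F < 144\sigma^2$. In either case $F = O(\theta^5 h + \theta^4\sigma + \sigma^2)$, which proves
(\ref{mer4}).

Let $h(x)$ be $|S|$ plus the number of indices $i \notin S$ with $|A_i| > x$. The left side of
(\ref{mer1}) is at most $2\int_0^{k/\sigma}\beta(h(x))\,dx$, and
$\int_0^{k/\sigma} h(x)\,dx \le |S|k/\sigma + k$. So (\ref{mer1}) follows from (\ref{mer4}).

The sets $B + C_j$ are disjoint by the definition of $\Gamma(S)$. The sets $A_i + A_j$ for good pairs
are disjoint from one another and from $B + A$. Put $t = s - |S|$ and $g(x) = f(x) - (x+1)|B|$. The sum
of $|A_i| + |A_j| - 1$ over all pairs outside $S$ equals $g(t)$. Using (\ref{mer1}) we obtain
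\begin{equation*}
E + s'|B| + g(t) \le T + O\bigl((|S| + \sigma)k\bigr).
\end{equation*}
The function $g$ is nondecreasing on the integers from $0$ to $k - |B|$, and
$s' - 1 \le t \le k - |B|$. Hence $s'|B| + g(t) \ge f(s'-1) \ge f(s') - k$. As $t + 1 \le s$, we also
have $s'|B| + g(t) \ge f(s) - |S|k - (s - s')|B|$. This proves (\ref{mer3}).
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We say that a set $B$ {\it saves} the real number $t$ if it lies in a progression of rank at most
$|B| - 1 - t$ and size at most $2^{|B|-1-t}$. Every set saves $0$. If two sets with at most one common
element save $t_1$ and $t_2$, then their union saves $t_1 + t_2$. To see this we add the two
progressions and translate, using one more step of length $2$ if the sets are disjoint. In particular, a
set saves whatever its subsets save.

\begin{lemma}\label{lemgap}
For each $t$, if $m(A)$ is large enough then $A$ saves $t$. If $m(A) \ge 1$ then $A$ saves $\frac25$,
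and if $m(A) \ge \kappa k$ then $A$ saves $\frac1{12}\sqrt{m(A)}$.
\end{lemma}

\begin{proof}
The support of a relation is a three-term progression or a parallelogram. It saves $\frac25$ because
$3 < 2^{8/5}$. This proves the second assertion.

There are at least $m(A)/3$ distinct supports. Let $q \ge 4$. If $m(A)$ is large, the sunflower lemma
\cite{erdos1960} gives $q$ supports of equal cardinality, any two of which meet in the same set $Y$. If
$|Y| \le 1$ then their union saves $2q/5$. A given set can be completed to a support by one more element
in at most three ways. So the only other case is that $Y = \{x, x'\}$ and the supports are
$\{x, x', x + y_j, x' \pm y_j\}$. Their union has $2q+2$ elements and lies in
$\{x, x'\} + \sum_j \{-y_j, 0, y_j\}$, so it again saves $2q/5$.

For the last assertion take $S$ from Corollary \ref{cormer} with $B = A$, and join two elements of $A$
if their difference lies in $S - S$. Partitioning the vertices that are not isolated into stars, we get
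$A \subseteq X + (S - S)$ with $|X| \le k - 100|S| - \frac1{12}\sqrt{m(A)}$. This set lies in a
progression of rank $|X| - 1 + |S|$ and size $2^{|X|-1}3^{|S|}$.
\end{proof}

Let $K$ be large and $T \le Kk$. Write $k = 2K - 1 + t$. If $t \le 0$ we use a progression of rank
$k-1$ and size $2^{k-1}$, and the inequality $2^{k-1}/k \le 2^{2K-2}/(2K-1)$. If $t > 0$ then
$m(A) \ge tk/2$, and it suffices to show that $A$ saves $t$. This follows from Lemma \ref{lemgap} in
each of the ranges
\begin{equation*}
0 < t \le \tfrac25, \qquad \tfrac25 < t \le 2\kappa, \qquad 2\kappa < t \le k/5000.
\end{equation*}

In the remaining range we have $k \ge (2 + 10^{-4})K$. Put $\rho = 32K$, $\theta = \rho^{1/6}$, and
$\sigma = \rho^{0.92}$. Theorem \ref{thmcov} with $B = C = A$ and $\tau = K$ gives a partition into at
most $\rho$ classes, and a progression that controls it. As long as some $S$ has
$p(S) \ge \theta|S| + \sigma$, we merge along $S$. This happens at most $\rho^{0.08}$ times, and the sum
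of the numbers $|S|$ is at most $\rho^{5/6}$. The partition is then stable, and we merge once more along
the set $S_0$ of Lemma \ref{lemmer3}. By Lemma \ref{lemmer2}(i) the final partition is controlled by a
symmetric progression $P$ of rank $O(\sigma)$ and size at most $\exp(O(\sigma\log\rho))k$. By
(\ref{mer3}) the number $s'$ of its classes satisfies
\begin{equation}\label{gap1}
s'\Bigl(1 - \frac{s'}{2k}\Bigr) \le K + o(K).
\end{equation}
The left side increases with $s'$ on $[0, k]$, and so $s' \le (2 - 10^{-5})K$. If $x_j$ is an element of
the $j$-th class, then
\begin{equation*}
A \subseteq x_1 + P + \sum_{j=2}^{s'} \{0, x_j - x_1\}.
\end{equation*}
This progression has rank at most $s' + o(K)$ and size at most $2^{s' + o(K)}k$, which proves the upper
bounds.

Finally, let $k = 2K-1$ be an integer and let $A = \{0, M, M^2, \dots, M^{k-1}\}$, so that $T \le Kk$.
Fix $H$ and let $M$ be large in terms of $H$ and $k$. Suppose that $A$ lies in a progression $P$ with at
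most $H$ elements. After discarding trivial steps we have $r \le H$ and $2 \le N_i \le H$. Let
$U \subseteq \R^r$ be spanned by the integer vectors $(n_i)$ with $|n_i| < N_i$ and $\sum n_i x_i = 0$.
For $1 \le j \le k-1$ choose such a vector with $\sum n_i x_i = M^j$ instead. These $k-1$ vectors are
independent modulo $U$, for otherwise $M$ would be a root of a nonzero integer polynomial with
coefficients bounded in terms of $H$ and $k$. So $k-1$ of the standard basis vectors are independent
modulo $U$, and their subset sums give distinct elements of $P$. Hence $r \ge 2K-2$ and
$|P| \ge 2^{2K-2}$, which is the value of (\ref{intro1}).

\section{Proof of Theorem \ref{thm2}}

We say that $B$ is {\it dense with difference} $u \not= 0$ if, after a translation,
\begin{equation*}
\{0, \ell u\} \subseteq B \subseteq \{0, u, \dots, \ell u\}, \quad\text{where $1 \le \ell < 2(|B| - 1)$.}
\end{equation*}
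Such a set contains two consecutive terms, so it determines $u$ up to sign.

We need the $3k-4$ theorem for distinct summands, due to Freiman, Lev and Smeliansky, and Stanchescu
(see \cite[Chapter 7]{grynkiewicz2013}). It states that if
$\ex(X, Y) \le \min\{|X|, |Y|\} - 3$, then $X$ and $Y$ lie in arithmetic progressions with the same
difference and with at most $|X| + \ex(X,Y)$ and $|Y| + \ex(X,Y)$ terms. It holds in $\Z^d$ because
$\ex(X,Y) \ge \min\{|X|, |Y|\} - 2$ when $X + Y$ is not collinear \cite{ruzsa1994b}. The conclusion is
elementary when $\ex(X,Y) = 0$ and both sets have at least two elements. Consequently, two sets with at
least two elements are dense with the same difference if
\begin{equation}\label{fin1}
10\ex(X, Y) \le \min\{|X|, |Y|\} - 1.
\end{equation}

\begin{lemma}\label{lemfin1}
Let $B$ be dense with difference $u$. Then every finite, nonempty set $C$ can be partitioned into at most
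$1 + \ex(B, C)/(|B|-1)$ pieces, each contained in a set $\{x, x+u, \dots, x+nu\}$, so that the sum of the
lengths $n$ is at most $6(|C| + \ex(B,C))$.
\end{lemma}

\begin{proof}
Split $C$ into cosets of $\Z u$, and split again at each gap of more than $\ell$ steps. The sets $B + C'$
for the pieces $C'$ are disjoint, and each has at least $|C'| + |B| - 1$ elements. This bounds the
number of pieces. It now suffices to show that a piece of length $n \ge 1$ has $|B + C'| - |B| \ge n/6$.
We may take $u = 1$. If $n \le \ell$, then $B$ meets at least $|B|n/2\ell \ge n/4$ residue classes
modulo $n$, and each of them contains an element of $(B + n) \setminus B$. If $n > \ell$, we can choose
$t + 1$ points of $C'$ with consecutive gaps in $(\ell, 2\ell]$, where $n \le 3t\ell \le 6t|B|$. Then
$|B + C'| \ge (t+1)|B|$.
\end{proof}

Now assume the hypotheses of Theorem \ref{thm2}. In the rest of this section the constants depend on
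$\vep$. By (\ref{vol2}) and (\ref{vol3}) we may suppose that $k$ is large. From (\ref{intro2}) we get
$T \le f(c)$ and $(k-c)^2 \ge 2\vep k^2 - k$. So with $\delta = \sqrt{\vep}$ we have
$k - c - 1 \ge \delta k$, and
\begin{equation}\label{fin2}
f(x) - T \ge f(x) - f(c) \ge \tfrac12\delta k(x - c) \quad\text{for $c \le x \le k$.}
\end{equation}
As $\mu(k,T) \ge 2^{c-2}\delta k$, it suffices by (\ref{vol2}) and (\ref{vol4}) to find a model of
weight at most $c + O(1)$. We may therefore assume that
\begin{equation}\label{fin3}
\text{every model of $A$ has weight at least $c$.}
\end{equation}
We say that a model has {\it level} $\rho \ge 1$ if
\begin{equation*}
s \le c + \rho, \qquad r \le \rho^{0.6}, \qquad D(L) \le 2^{\rho^{0.6}}k.
\end{equation*}
Its weight is then at most $c + 3\rho$. The partition into single points, with $L = \{0\}$, has level
$k$. So Theorem \ref{thm2} follows by repeated use of the next lemma.

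\begin{lemma}\label{lemfin2}
Assume {\rm (\ref{fin3})}. There is a constant $\rho_0$ such that if $\rho_0 \le \rho \le k$ and $A$ has
a model of level $\rho$, then $A$ has a model of level $\rho^{0.99}$.
\end{lemma}

\begin{proof}
Put $\theta = \rho^{1/6}$ and $\sigma = \rho^{0.92}$. As long as some $S$ has
$p(S) \ge \theta|S| + \sigma$, we merge along $S$ using Lemma \ref{lemmer2}(ii). We claim that each step
lowers the weight by at least $p(S)/2$. If this holds for the steps made so far, then by (\ref{fin3})
the sum of their numbers $p(S)$ is at most $6\rho$. So the current rank satisfies
$r \le \rho^{0.6} + 6\rho/\theta \le 7\rho^{5/6}$. At the next step we then have
$r + |S| \le p(S)/100$, and the claim follows. There are at most $6\rho^{0.08}$ steps, and each
multiplies $D(L)$ by $\exp(O(\rho^{5/6}\log\rho))$ at most. We arrive at a model with a
$(\theta,\sigma)$-stable partition $A_1, \dots, A_s$, and with
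\begin{equation*}
\Psi \le c + 3\rho, \qquad r \le \sigma, \qquad D(L) \le 2^{\sigma}k.
\end{equation*}

We use the notation of Lemma \ref{lemmer3} for this partition. Let $S \supseteq S_0$ have
$|S| \le \rho$, and put $\omega = (|S| + \sigma)\log\rho$. Either $p(S) < 100(r + |S|)$, or
$p(S) \le 6\rho$ by (\ref{fin3}). Thus $p(S) = O(\rho)$, and merging along $S$ gives a model of weight
at most $s' + O(\omega)$. By (\ref{fin3}) we have $s' \ge c - O(\omega)$, and so
$f(s') \ge T - O(\omega k)$. From (\ref{mer3}) and (\ref{fin2}) we conclude that
\begin{equation}\label{fin4}
s' = c + O(\omega), \quad\text{and}\quad E = O(\omega k).
\end{equation}

Suppose first that some collection of at most $\rho^{0.96}$ classes contains $\delta k/10$ or more
elements. Let $S$ consist of their indices and $S_0$. Then $|B| \ge \delta k/10$, and $B$ lies in one of
the classes $C_j$. By (\ref{fin4}) we can apply Corollary \ref{corcov} to $C_1, \dots, C_{s'}$ with
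$\tau = \rho^{0.97}$. This gives a model of level $\rho^{0.99}$.

From now on we suppose that
\begin{equation}\label{fin5}
\text{any $\rho^{0.96}$ or fewer classes contain fewer than $\delta k/10$ elements.}
\end{equation}
Take $S = S_0$. If $s > c$, then (\ref{mer3}), (\ref{fin2}), and (\ref{fin5}) give
\begin{equation*}
\tfrac12\delta k(s - c) \le \tfrac1{10}\delta k(s - s') + O(\sigma k).
\end{equation*}
So by (\ref{fin4}) we have in any case
\begin{equation}\label{fin6}
s \le c + O(\sigma\log\rho).
\end{equation}
Write $v_i = |A_i| - 1$, so that $\sum v_i = k - s \ge 0.9\,\delta k$. By (\ref{mer1}) and (\ref{fin4}),
the good and bad pairs for $S_0$ satisfy
\begin{equation}\label{fin7}
\sum_{\text{bad}} (v_i + v_j) + \sum_{\text{good}} \ex(A_i, A_j) = O(\sigma k\log\rho).
\end{equation}

Let $I$ be the set of $i \notin S_0$ with $|A_i| \le k\rho^{-0.95}$. By (\ref{fin5}) we have
$\sum_{i \in I} v_i \ge 0.8\,\delta k$. Call a pair from $I$ {\it tight} if it is good and
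$10\ex(A_i, A_j) \le \min\{v_i, v_j\}$. As $v_i v_j \le k\rho^{-0.95}\min\{v_i, v_j\}$, it follows from
(\ref{fin7}) that the sum of $v_i v_j$ over the pairs from $I$ that are not tight is
$O(k^2\rho^{-0.02})$. By averaging there is an index $i$ in $I$ with $v_i > 0$ such that the set $J$ of
all $j$ with $v_j > 0$ and $\{i, j\}$ tight satisfies
\begin{equation}\label{fin8}
\sum_{j \in J} v_j \ge 0.7\,\delta k.
\end{equation}
By (\ref{fin1}) the classes $A_j$ with $j$ in $J$ are all dense with the same difference $u$, namely
that of $A_i$.

Call an index $i \notin S_0$ {\it regular} if there is $j$ in $J$ such that $\{i, j\}$ is good and
$\ex(A_i, A_j) < v_j$. By Lemma \ref{lemfin1} each regular class is a single piece, and by (\ref{fin7})
the total length of these pieces is $O(\sigma k\log\rho)$. If $i \notin S_0$ is not regular, then each
pair $\{i, j\}$ with $j$ in $J$ contributes at least $v_j$ to (\ref{fin7}). By (\ref{fin8}) there are
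$O(\sigma\log\rho)$ such indices $i$.

Now let $S$ consist of $S_0$ and all the indices that are not regular. We apply (\ref{fin4}) to this
set, for which $\omega = O(\sigma\log^2\rho)$. By (\ref{fin6}) we have $p(S) = s - s' = O(\omega)$, so
fewer than $\rho^{0.96}$ vertices of $\Gamma(S)$ are not isolated. By (\ref{fin5}) and (\ref{fin8}), the
sum of $v_j$ over the isolated vertices $j$ in $J$ is at least $0.6\,\delta k$. Each of these classes
$A_j$ occurs among $C_1, \dots, C_{s'}$. Since $E = O(\omega k)$, one of them satisfies
\begin{equation*}
\ex(B, A_j) \le |B + A_j| - |B| = O(\omega v_j), \quad\text{where $B = A_S$.}
\end{equation*}
By Lemma \ref{lemfin1} the set $B$ can be partitioned into $O(\omega)$ pieces of total length
$O(\omega k)$. Together with the regular classes, these partition $A$ into at most $c + O(\omega)$
pieces with difference $u$ and total length $O(\omega k)$. Lemma \ref{lemvol2} with $\psi(n) = nu$
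gives a model of rank at most $1$ with $D(L) = O(\omega k)$. This model has level $\rho^{0.99}$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

Suppose that $B \subseteq A$ is nonempty and $m(B) \ge \kappa|B|$. For the partition of $A$ into single
points, the set $S$ of Corollary \ref{cormer} has $p(S) \ge 100|S| + \frac1{12}\sqrt{m(B)}$. Lemma
\ref{lemmer2}(ii) with $L = \{0\}$, followed by (\ref{vol4}), gives
\begin{equation}\label{last1}
D(R) \le 2^{k - \sqrt{m(B)}/24}.
\end{equation}
The set $\{0, 1, 2, 4, \dots, 2^{k-2}\}$ has $m(A) = k-2$ and $D(R) = 2^{k-2}$. We show that a slightly
larger value of $m(A)$ forces a much smaller volume.

\begin{lemma}\label{lemlast}
Let $\vep > 0$. If $m(A) \ge (1 + \vep)k$, then $D(R) = o(2^k)$ as $k \rightarrow \infty$.
\end{lemma}

\begin{proof}
Let $B$ be the union of the supports of the relations with four distinct terms. There are only $k$ pairs
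$\{a, a\}$, so $m(B) \ge m(A) - k \ge \vep k$. Put $\eta = \vep/\kappa$. If $|B| \le \eta k$, the lemma
follows from (\ref{last1}).

Otherwise the relations with four distinct terms span a space of dimension at least $\eta k/4$. Choose a
basis from among them, and extend it to a basis of $R$ consisting of relations. At most $k - \eta k/4$
members of this basis are three-term progressions, so at least $\eta k/4$ elements of $A$ are not the
midpoint of any of them. At most $\eta k/8$ elements occur in more than $h = 32/\eta$ members of the
basis. We can therefore find a set $Y$ of at least $\eta k/(24h + 8)$ elements that are not midpoints,
such that each occurs in at most $h$ members of the basis and no two occur in the same member.

For each member of the basis select at random one of the two summands in (\ref{vol1}), and regard it as
an edge on the vertex set $A$. The elements of $Y$ are isolated independently, each with probability at
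least $2^{-h}$. If the selected vectors are linearly independent, then the edges form a forest with
$d+1$ components, and the number $\xi$ of isolated elements of $Y$ is at most $d + 1$. The probability
of this is at most $2^{d+1}$ times the mean of $2^{-\xi}$. As there are $2^{k-1-d}$ selections, Lemma
\ref{lemvol1} gives
\begin{equation*}
D(R) \le 2^k \bigl(1 - 2^{-h-1}\bigr)^{|Y|} = o(2^k). \qedhere
\end{equation*}
\end{proof}

Now let $T \le (\frac n2 - \vep)k$. The case $k = 1$ is trivial. If $2 \le k \le n$, then (\ref{vol2})
and (\ref{vol3}) give $\vol(A) \le 2^{k-1-d} + d \le 2^{k-2} + 1$. This implies (\ref{intro4}), because
$(2^{k-2}+1)/k$ is nondecreasing in $k$.

If $k = n + t$ with $t \ge 1$, then
\begin{equation*}
m(A) \ge \Bigl(\frac{t+1}{2} + \vep\Bigr)k.
\end{equation*}
For $t \le 2\kappa$, Lemma \ref{lemlast} gives $D(R) = o(2^n)$. For $2\kappa < t \le k/5000$, the
inequality (\ref{last1}) with $B = A$ gives $D(R) \le 2^{k-2t} = 2^{n-t}$. In both cases
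$\vol(A) \le 2^{n-2}$ when $n$ is large.

Finally, if $t > k/5000$ then $T \le 0.4999\,k^2$, and Theorem \ref{thm2} gives $\vol(A) = O(2^c k)$. By
(\ref{intro2}), the inequality (\ref{gap1}) holds with $c$ in place of $s'$ and with $K = n/2$. As
$k \ge (2 + 10^{-4})K$, we get $c \le (2 - 10^{-5})n/2$, and (\ref{intro4}) follows for large $n$.

\begin{thebibliography}{99}

\bibitem{akhtari2024} S.~Akhtari and J.~D.~Vaaler, A bound for the exterior product of $S$-units,
{\it Algebra Number Theory} {\bf 18} (2024).

\bibitem{bilu1999} Y.~Bilu, Structure of sets with small sumset, {\it Ast\'erisque} {\bf 258} (1999),
77--108.

\bibitem{chang2002} M.-C.~Chang, A polynomial bound in Freiman's theorem, {\it Duke Math. J.} {\bf 113}
(2002), 399--419.

\bibitem{erdos1960} P.~Erd\H{o}s and R.~Rado, Intersection theorems for systems of sets,
{\it J. London Math. Soc.} {\bf 35} (1960), 85--90.

\bibitem{evenzohar2012} C.~Even-Zohar, On sums of generating sets in $\Z_2^n$,
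{\it Combin. Probab. Comput.} {\bf 21} (2012), 916--941.

\bibitem{evenzohar2014} C.~Even-Zohar and S.~Lovett, The Freiman--Ruzsa theorem over finite fields,
{\it J. Combin. Theory Ser. A} {\bf 125} (2014), 333--341.

\bibitem{fei2026} Y.~Fei, Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma,
arXiv:2611.38354.

\bibitem{freiman1973} G.~A.~Freiman, {\it Foundations of a Structural Theory of Set Addition},
Amer. Math. Soc., 1973.

\bibitem{freiman2014} G.~A.~Freiman, On the additive volume of sets of integers, arXiv:1412.5082.

\bibitem{freiman2016} G.~A.~Freiman and O.~Serra, On doubling and volume: chains, arXiv:1608.04916.

\bibitem{freiman2018} G.~A.~Freiman, O.~Serra, and C.~Spiegel, Additive volume of sets contained in few
arithmetic progressions, arXiv:1808.08455.

\bibitem{green2009} B.~Green and T.~Tao, Freiman's theorem in finite fields via extremal set theory,
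{\it Combin. Probab. Comput.} {\bf 18} (2009), 335--355.

\bibitem{grynkiewicz2013} D.~J.~Grynkiewicz, {\it Structural Additive Theory}, Springer, 2013.

\bibitem{hosseini2026} K.~Hosseini, Z.~Kelley, and S.~Lovett, Improvements and barriers on the
Bogolyubov--Ruzsa theorem, arXiv:2612.03344.

\bibitem{konyagin2000} S.~V.~Konyagin and V.~F.~Lev, Combinatorics and linear algebra of Freiman's
isomorphism, {\it Mathematika} {\bf 47} (2000), 39--51.

\bibitem{raghavan2025} R.~Raghavan, Improved bounds for the Freiman--Ruzsa theorem, arXiv:2512.11217.

\bibitem{ruzsa1994} I.~Z.~Ruzsa, Generalized arithmetical progressions and sumsets,
{\it Acta Math. Hungar.} {\bf 65} (1994), 379--388.

\bibitem{ruzsa1994b} I.~Z.~Ruzsa, Sum of sets in several dimensions, {\it Combinatorica} {\bf 14}
(1994), 485--490.

\bibitem{sanders2012} T.~Sanders, On the Bogolyubov--Ruzsa lemma, {\it Anal. PDE} {\bf 5} (2012),
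627--655.

\bibitem{sanders2013} T.~Sanders, The structure theory of set addition revisited,
{\it Bull. Amer. Math. Soc.} {\bf 50} (2013), 93--127.

\bibitem{schinzel1978} A.~Schinzel, An inequality for determinants with real entries,
{\it Colloq. Math.} {\bf 38} (1978), 319--321.

\bibitem{schneider2014} R.~Schneider, {\it Convex Bodies: The Brunn--Minkowski Theory}, second edition,
Cambridge Univ. Press, 2014.

\bibitem{schoen2011} T.~Schoen, Near optimal bounds in Freiman's theorem, {\it Duke Math. J.} {\bf 158}
(2011), 1--12.

\bibitem{tao2006} T.~Tao and V.~Vu, {\it Additive Combinatorics}, Cambridge Univ. Press, 2006.

\end{thebibliography}

\end{document}
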